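\documentclass[oneside,10pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\sh}{\mathbin{\#}}
\newcommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\id}{id}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Homomorphisms of Hamiltonian groups]{A normal form with counter terms for Hamiltonian diffeomorphisms and generalization of Banyaga's isomorphism theorem}
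\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the homomorphisms from the group of Hamiltonian diffeomorphisms of a closed symplectic manifold $M$, real analytic or smooth, to the symplectomorphism group of a closed manifold $N$. No continuity is assumed. Each homomorphism is Lipschitz for Hofer's metric, and is generated by a moment map whose values are measures on $M$ with at most $\dim N/\dim M$ atoms. This answers the Hamiltonian form of a question of Ghys. It also extends Banyaga's isomorphism theorem to the analytic category, where no diffeomorphism has small support. The proof rests on a normal form with finitely many counter terms, which are then eliminated.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and results}

Let $(M,\Omega_M)$ and $(N,\Omega_N)$ be closed connected symplectic manifolds of positive dimension. A diffeomorphism $p:N\to M$ such that $\Omega_N=a\,p^*\Omega_M$, with $a$ constant, induces an isomorphism
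\[
\Symp(M)\to\Symp(N),\qquad g\mapsto p^{-1}\circ g\circ p .
\]
Banyaga proved in \cite{Ban88} that there is no other isomorphism between these abstract groups. His theorem is the symplectic counterpart of Filipkiewicz's theorem on full diffeomorphism groups \cite{Fil}.

In 1991 Ghys \cite{Ghy} raised the corresponding problem for homomorphisms: does a non-trivial homomorphism $\Diff^\infty_0(M)\to\Diff^\infty_0(N)$ force $\dim M\le\dim N$? Mann \cite{Man} treated one-dimensional targets. Hurtado \cite{Hur} answered the question in general by proving that such homomorphisms are continuous, and Chen and Mann \cite{CM} classified their orbits.

All these proofs work with diffeomorphisms supported in small balls, and a real analytic group has none. For analytic symplectic manifolds the isomorphism problem has been solved for Lie algebras, by Atkin and Grabowski \cite{AG}. On the algebraic structure of analytic groups, the closest results are Herman's theorem that $\Diff^\omega_0(\mathbb T^n)$ is simple \cite{Her} and Tsuboi's perfectness theorems for manifolds with suitable circle actions \cite{Tsu}. We know of no analytic version of Banyaga's theorem, even for $M=N=S^2$. Nor do we know an answer to Ghys' question for Hamiltonian groups, in either category.

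We settle both problems. We first prove a normal form for analytic Hamiltonian diffeomorphisms close to the identity, and then deduce from it that homomorphisms are automatically continuous.

\subsection*{A normal form for Hamiltonian diffeomorphisms}
Suppose that $M$ and $\Omega_M$ are real analytic. Every symplectic manifold has such an analytic structure \cite{KL}. Let $\Ham^\infty(M)$ be the group of Hamiltonian diffeomorphisms and
\[
G=\Ham^\omega(M)
\]
the subgroup of its real analytic elements. We write $\ph^u$ for the time-one map of a Hamiltonian $u=(u_t)_{0\le t\le1}$, and $\ph_H^t$ for the flow of a function $H$. A Hamiltonian is called analytic if it extends holomorphically to a complex tube $M_r$ around $M$, of width $r$ independent of $t$; section \ref{setting} gives the precise definitions. For $F\in G$ let
\[
\cC(F)=\{aF^{-1}a^{-1}\,bFb^{-1}:\ a,b\in G\}.
\]
This set lies in $[G,G]$ and is invariant under conjugation and inversion.

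\begin{main}[Normal form]\label{A}
There exist analytic functions $Z_1,\dots,Z_J$ on $M$ and $\delta_0>0$ with the following property. Let $F_j=\ph_{Z_j}^{\delta_j}$, with arbitrary $0<\delta_j\le\delta_0$. For every small enough $r>0$ there is a finite dimensional space $\Lambda$ of analytic functions such that every Hamiltonian $u$ which is sufficiently small on $M_r$ satisfies
\[
\ph^u=\ph^{\lambda}\circ C_J\circ\dots\circ C_1,\qquad C_j\in\cC(F_j).
\]
The counter term $\lambda$ is a Hamiltonian with values in $\Lambda$, which depends analytically on $u$.
\end{main}

The strategy is that of Arnold \cite{Arn} and Moser \cite{Mos}, in the form given to it for diffeomorphisms by Massetti \cite{Mas}. All the analysis goes into an equation which can be solved up to finitely many counter terms. These are removed afterwards, using free parameters and the ordinary implicit function theorem. Herman \cite{Her} already used Arnold's normal form to study a diffeomorphism group.

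A general manifold carries no Diophantine rotation, so here finite codimension has another source: conjugating suitable pieces of $\ph^u$ by the $F_j$ \emph{increases} the width of analyticity, and this gives compactness. The pieces come from a Hamiltonian version of Forstneri\v c's splitting lemma \cite[Theorem 4.1]{For}, applied along Grauert's bumps \cite{Gra}. The equation that we then solve is modelled on Mather's fixed point argument \cite{Mat}. It is essential for what follows that the $F_j$ may be arbitrarily close to the identity while their number stays fixed.

\subsection*{A generalization of Banyaga's theorem}
Hofer's norm is
\[
\|g\|=\inf\Big\{\int_0^1\osc u_t\,dt:\ \ph^u=g\Big\},\qquad \osc=\max-\min .
\]
It is invariant under conjugation, and it vanishes only at the identity by a theorem of Lalonde and McDuff \cite{LM}. We denote by $\mean H$ the mean of $H$ for the Liouville measure.

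\begin{main}\label{B}
Let $*\in\{\omega,\infty\}$ and let $\Phi:\Ham^*(M)\to\Symp^\infty(N)$ be any group homomorphism. Then $\Phi$ takes its values in $\Ham^\infty(N)$ and is Lipschitz for Hofer's norms. Moreover there are signed measures $\sigma_y$ on $M$, $y\in N$, each supported on at most $\dim N/\dim M$ points, such that
\[
(\psi H)(y)=\int_M\big(H-\mean H\big)\,d\sigma_y
\]
defines a continuous homomorphism of Lie algebras $\psi:C^\infty(M)\to C^\infty(N)$, and
\[
\Phi(\ph^u)=\ph^{\psi u}
\]
for every Hamiltonian $u$ of class $C^*$.
\end{main}

The diagonal action on $M^k$, with the form $a_1\Omega_M\oplus\dots\oplus a_k\Omega_M$, has $\sigma_y=\sum a_i\delta_{y_i}$. So the bound on the number of atoms is optimal.

\begin{main}\label{Cthm}
If the homomorphism $\Phi$ of Theorem \ref{B} is not trivial, then $\dim M\le\dim N$. In case of equality there are a finite covering $p:N\to M$ and a constant $a\neq0$ such that $\Omega_N=a\,p^*\Omega_M$ and $p\circ\Phi(g)=g\circ p$ for all $g$.
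\end{main}

When both manifolds are analytic we obtain the analytic form of Banyaga's theorem.

\begin{main}\label{D}
Let $\Gamma$ and $\Gamma'$ be groups such that
\[
\Ham^\omega(M)\subset\Gamma\subset\Symp^\omega(M),\qquad \Ham^\omega(N)\subset\Gamma'\subset\Symp^\omega(N).
\]
Every group isomorphism $\Gamma\to\Gamma'$ is of the form $g\mapsto p^{-1}\circ g\circ p$, where $p:N\to M$ is a real analytic diffeomorphism and $\Omega_N=a\,p^*\Omega_M$ for a constant $a$.
\end{main}

The idea of deducing continuity from products of commutators goes back to van der Waerden \cite{vdW}; Dowerk and Thom \cite{DT} used it for separable targets with invariant metrics. Our treatment of subalgebras of finite codimension follows the method of \cite{AG}.

Sections \ref{setting} and \ref{linear} introduce the function spaces and solve two linear equations. Theorem \ref{A} is proved in section \ref{inversion}, and Theorems \ref{B}, \ref{Cthm} and \ref{D} in section \ref{banyaga}. The appendices contain a Newton scheme and a lemma on generating Hamiltonians.

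\section{The functional setting}\label{setting}

Until further notice $M$ is analytic. We write $\Omega=\Omega_M$, $\dim M=2n$, and $\{H,K\}=dK(X_H)$, where $X_H$ is the Hamiltonian vector field of $H$.

\subsection{Hamiltonians}
A path is \emph{regulated} if it is a uniform limit of step maps. Our Hamiltonians are regulated paths of functions. This changes neither the group $\Ham^\infty$ nor Hofer's norm (Appendix \ref{generating}). If $\ph^u_t$ is the flow of $u$ and $F$ is symplectic, the Hamiltonians
\begin{equation}\label{law}
(u\sh v)_t=u_t+v_t\circ(\ph^u_t)^{-1},\qquad \bar u_t=-u_t\circ\ph^u_t,\qquad u_t\circ F
\end{equation}
generate $\ph^u_t\ph^v_t$, $(\ph_t^u)^{-1}$ and $F^{-1}\ph^u_tF$ respectively. In particular
\begin{equation}\label{difference}
(\bar u\sh v)_t=(v_t-u_t)\circ\ph^u_t,\qquad \|(\ph^u)^{-1}\ph^v\|\le\int_0^1\osc(v_t-u_t)\,dt .
\end{equation}

\subsection{Complex extensions}
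Embed $M$ analytically in $\R^\ell$ \cite{Gra}, with coordinates $z_1,\dots,z_\ell$. Let $M_\C\subset\C^\ell$ be its complexification, and $\pi$ the holomorphic extension of the nearest point retraction onto $M$. The map $(x,v)\mapsto\pi(x+iv)$ identifies a neighborhood of the zero section of $TM$ with a neighborhood of $M$ in $M_\C$. Complex conjugation becomes $v\mapsto-v$. The holomorphic extension of an analytic diffeomorphism $F$ of $M$ reads
\begin{equation}\label{tangent}
F(x,v)=(F(x),dF(x)\cdot v)+O(|v|^2).
\end{equation}

Let $M_s=\{|v|<s\}$. Since $|v|^2=|\operatorname{Im}z|^2+O(|v|^3)$, we can fix $s_0<1$ such that, near the closure of $M_{s_0}$, the function $|v|^2$ is strictly plurisubharmonic and $\Omega$ is a holomorphic symplectic form. The tubes $M_s$, $s\le s_0$, are Stein.

Let $SM$ be the unit tangent bundle. For a smooth even function $w:SM\to[1,2]$ and $0<r\le s_0/4$, put
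\[
|(x,v)|_w=\frac{|v|}{w(x,v/|v|)},\qquad D_r(w)=\{z:\ |z|_w<r\}.
\]
The function $|\cdot|_w$, extended by $0$ on $M$, is Lipschitz.

\begin{lemma}[Deformed tubes]\label{stein}
There is $\eta_0\in(0,1)$, independent of $r$, such that $D_r(w)$ is Stein whenever $\|w-1\|_{C^2}\le\eta_0$.
\end{lemma}

\begin{proof}
Fix a smooth $\zeta:\R\to[0,1]$ equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[1/2,\infty)$. Then $D_r(w)=\{\rho<0\}$, where
\[
\rho=|v|^2-r^2-r^2\zeta(|v|/r)\,(w^2-1).
\]
The last term is supported in $|v|\ge r/4$, where each derivative costs at most a factor $C/r$. Its $C^2$ norm is thus at most $C\eta_0$. For small $\eta_0$ the function $\rho$ is strictly plurisubharmonic, and so is the exhaustion function $-\log(-\rho)$.
\end{proof}

We call $w$ \emph{admissible} if it is smooth and even, $w\ge1$ and $\|w-1\|_{C^2}\le\eta_0$.

\subsection{Spaces of Hamiltonians}
Let $\cH(D)$ be the Banach space of bounded holomorphic functions on $D=D_r(w)$. Let $\cP(D)$ be the Banach space of regulated paths $[0,1]\to\cH(D)$. Both carry the supremum norm $|\cdot|$. For $D=M_s$ we write $\cH_s$, $\cP_s$ and $|\cdot|_s$. An element is \emph{real} if it is real on $M$.

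The analytic Hamiltonians are the real elements of the spaces $\cP_s$. Their time-one maps are exactly the elements of $G$ (Lemma \ref{gen}). Approximating Hamiltonians by polynomials, one sees that $G$ is $C^\infty$-dense in $\Ham^\infty(M)$.

\begin{lemma}[Composition]\label{comp}
Let $w$ be admissible, $0<d<r\le s_0/4$ and $u,v\in\cP(D_r(w))$, with $|u|\le d^2/C$. Then \eqref{law} defines $u\sh v$ and $\bar u$ in $\cP(D_{r-d}(w))$, holomorphically in $(u,v)$, and in that space
\[
|u\sh v-u-v|\le Cd^{-2}|u|\,|v|,\qquad |\bar u+u|\le Cd^{-2}|u|^2 .
\]
The constant $C$ does not depend on $w$, $r$ or $d$.
\end{lemma}

\begin{proof}
The distance from $D_{r'-d/2}(w)$ to the complement of $D_{r'}(w)$ is at least a constant times $d$. By Cauchy's inequality, $|X_u|\le C|u|/d$ and $|dv|\le C|v|/d$ on $D_{r-d/2}(w)$. Hence $\ph^u_t$ and its inverse are defined on a neighborhood of the closure of $D_{r-d}(w)$, and move points by at most $C|u|/d$. The estimates follow. The new paths are regulated because the flow is continuous in $t$. Their values at each $(t,z)$ are holomorphic in $(u,v)$ and locally uniformly bounded, which gives holomorphy in norm.
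\end{proof}

A germ at $0$ of a map between such spaces of paths is called \emph{regular} if it is holomorphic, fixes $0$, preserves reality, and has a derivative at $0$ of the form $(u_t)\mapsto(Ku_t)$, for a single bounded operator $K$. The operations of Lemma \ref{comp} are regular, and compositions of regular maps are regular.

\section{Linear equations}\label{linear}

The first equation will separate the singularities of a Hamiltonian. The second will serve to eliminate the counter terms.

We say that $(w,\alpha,\beta)$ is a \emph{pair of bumps} if $\alpha,\beta\ge0$ have disjoint supports in $SM$, and if $w$, $w+\alpha$, $w+\beta$ and $w+\alpha+\beta$ are admissible. We then write
\[
D_r=D_r(w),\qquad A_r=D_r(w+\alpha),\qquad B_r=D_r(w+\beta).
\]
Thus $A_r\cap B_r=D_r$, and $A_r\cup B_r=D_r(w+\alpha+\beta)$ is Stein.

\begin{lemma}[Splitting a function]\label{cousin}
Fix a pair of bumps and $r_0\le s_0/4$. For $r_0/2\le r\le r_0$ and $0<d<r$, every $u\in\cH(D_r)$ can be written $u=a+b$ on $D_{r-d}$, with $a\in\cH(A_{r-d})$, $b\in\cH(B_{r-d})$ and
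\[
|a|,\,|b|\le Cd^{-2n}|u|.
\]
The maps $u\mapsto a,b$ are linear and preserve reality, and $C$ does not depend on $r$ or $d$.
\end{lemma}

\begin{proof}
Choose a smooth function $\chi_0$ on $SM$ equal to $0$ near the support of $\alpha$ and to $1$ near that of $\beta$. Put $\chi=\zeta(|v|/r)\chi_0(x,v/|v|)$. Then $\chi=0$ near $A_r\setminus D_r$ and $\chi=1$ near $B_r\setminus D_r$. So $\chi u$ extends by zero to $A_r$, and $(1-\chi)u$ extends by zero to $B_r$. Likewise $\gamma=u\,\bar\partial\chi$ extends by zero to a smooth $\bar\partial$-closed form on $A_r\cup B_r$, bounded by $C|u|$.

We use H\"ormander's theorem in the following form \cite[VIII.6]{Dem}. On any Stein open subset of $M_{s_0}$, the equation $\bar\partial q=\gamma$, for a $\bar\partial$-closed $(0,1)$-form $\gamma\in L^2$, has a solution with $\|q\|_{L^2}\le C\|\gamma\|_{L^2}$. The constant is independent of the subset, because one may use as weight a fixed multiple of $|z|^2$, large enough to dominate the Ricci curvature of $M_{s_0}$.

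Let $q$ be the solution of least norm on $A_r\cup B_r$; it is linear in $u$. The functions $a=\chi u-q$ and $b=(1-\chi)u+q$ are holomorphic on $A_r$ and $B_r$, with $L^2$ norms at most $C|u|$. The mean value inequality in complex dimension $2n$ gives the estimate. To preserve reality, average the two operators with their conjugates under the involution $u(x,v)\mapsto\overline{u(x,-v)}$.
\end{proof}

We shall use the identity
\begin{equation}\label{bracket}
d(a\,dz_i\wedge\Omega^{n-1})=c_n\{z_i,a\}\,\Omega^n,
\end{equation}
where $c_n\ne0$ is a constant. Let $\cO(M_s)$ be the space of all holomorphic functions on $M_s$.

\begin{lemma}[Sums of brackets]\label{brackets}
For $s\le s_0$ and every real $f\in\cO(M_s)$ there are real $a_i\in\cO(M_s)$ such that $f=\mean f+\sum_{i=1}^\ell\{z_i,a_i\}$.
\end{lemma}

\begin{proof}
The tube $M_s$ is Stein, so its holomorphic de Rham complex computes its cohomology. It retracts onto $M$, hence $(f-\mean f)\Omega^n=d\beta$ with $\beta$ holomorphic. Since $\Omega$ is non-degenerate, $\beta=\alpha\wedge\Omega^{n-1}$ for a holomorphic $1$-form $\alpha$. The $dz_i$ generate the cotangent sheaf, so Cartan's Theorem B gives $\alpha=c_n^{-1}\sum a_i\,dz_i$. Apply \eqref{bracket} and take real parts on $M$.
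\end{proof}

\section{Inversion of the normal form operator}\label{inversion}

We first choose the functions $Z_j$ of Theorem \ref{A}. Each $F_j$ will push a part of the boundary of a tube inwards.

\begin{lemma}[Contracting flows]\label{contract}
There exist analytic functions $Z_1,\dots,Z_J$ and $\delta_0>0$ with the following property. If $F_j=\ph^{\delta_j}_{Z_j}$ with $0<\delta_j\le\delta_0$, there are $\kappa>0$ and pairs of bumps $(w_{j-1},\alpha_j,\beta_j)$, $1\le j\le J$, such that
\[
w_0=1,\qquad w_j=w_{j-1}+\alpha_j,\qquad w_J\ge1+\kappa,
\]
and, for all small enough $r$,
\begin{equation}\label{inclusion}
F_j\big(D_r(w_j)\big)\subset D_r(w_{j-1}+\beta_j).
\end{equation}
\end{lemma}

\begin{proof}
Given $(x,v)\in SM$, some quadratic function $Z$ in a Darboux chart satisfies $X_Z(x)=0$ and $dX_Z(x)\cdot v=-v$. A polynomial on $\R^\ell$ whose restriction to $M$ has the same $2$-jet at $x$ has the same property. By compactness, $SM$ is covered by finitely many symmetric open sets
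\[
V_j=\{(x,v):\ (dX_{Z_j}(x)\cdot v)\cdot v<-1/2\},
\]
where $X_{Z_j}$ is viewed as a map to $\R^\ell$. Choose smooth even functions $\alpha_j^0,\beta_j^0:SM\to[0,1]$ with disjoint supports, such that $\sum_j\alpha^0_j\ge1$ and $\beta^0_j=1$ near $SM\setminus V_j$. Fix $\eta>0$ such that each $\beta_j=\eta\beta_j^0$ has $C^2$ norm at most $\eta_0/2$.

We claim that, if $\delta_0$ is small,
\begin{equation}\label{strict}
\big|(F_j(x),dF_j(x)\cdot v)\big|_{1+\beta_j}<1\qquad\text{for all }(x,v)\in SM .
\end{equation}
On $V_j$, the derivative of $|d\ph_{Z_j}^\delta\cdot v|^2$ with respect to $\delta$ is at most $-1+O(\delta)$, so $|dF_j\cdot v|<1$. Off $V_j$, the direction of the image stays in the set where $\beta_j=\eta$, and $|dF_j\cdot v|<1+\eta$. This proves the claim.

Now fix the $\delta_j$. Choose $\kappa>0$ so small that the left side of \eqref{strict} is at most $(1+2J\kappa)^{-1}$, and that $\kappa\sum_j\|\alpha_j^0\|_{C^2}\le\eta_0/2$. Put $\alpha_j=\kappa\alpha_j^0$. We obtain pairs of bumps, with $w_j\le1+J\kappa$ and $w_J\ge1+\kappa$. By \eqref{tangent}, for $z=(x,v)$ with $|v|$ small,
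\[
|F_j(z)|_{w_{j-1}+\beta_j}\le|F_j(z)|_{1+\beta_j}\le\frac{|v|}{1+2J\kappa}+C|v|^2\le\frac{|v|}{1+J\kappa}\le|z|_{w_j}. \qedhere
\]
\end{proof}

We keep these $F_j$ for the rest of the section.

\begin{prop}[Gain of analyticity]\label{gain}
There is $\theta\in(1/2,1)$ such that, for every small enough $r$, there exists a regular map $R:\cP_{\theta r}\to\cP_{r/\theta}$ satisfying
\[
\ph^u\in\ph^{R(u)}\,\cC(F_J)\cdots\cC(F_1)
\]
for all small real $u$.
\end{prop}

\begin{proof}
Choose $\theta$ with $\theta^{2J+2}(1+\kappa)\ge1$. Let $u\in\cP(D_\rho(w_{j-1}))$ be small, with $\rho\le r$. Proposition \ref{split}, the non-linear version of Lemma \ref{cousin}, gives
\[
a\in\cP(D_{\theta\rho}(w_j)),\qquad b\in\cP(D_{\theta\rho}(w_{j-1}+\beta_j)),
\]
depending regularly on $u$, with $\ph^u=\ph^a\ph^b$ when $u$ is real. By \eqref{inclusion}, $b\circ F_j$ is defined on the same domain as $a$. Hence
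\[
R_j(u)=a\sh(b\circ F_j)
\]
is a regular map with values in $\cP(D_{\theta^2\rho}(w_j))$, and
\[
\ph^u=\ph^{R_j(u)}\circ F_j^{-1}(\ph^b)^{-1}F_j\,\ph^b\in\ph^{R_j(u)}\,\cC(F_j).
\]
Starting from $\rho=\theta r$, let $R=R_J\circ\dots\circ R_1$. Its values are defined on $D_{\theta^{2J+1}r}(w_J)$, which contains $M_{r/\theta}$.
\end{proof}

From now on all functions are real, and $\cH_s$, $\cP_s$, $\cO(M_s)$ denote the spaces of real elements. If $E$ is a Banach space, $\cP[E]$ is the space of regulated paths in $E$. The following is the functional form of Theorem \ref{A}.

\begin{thm}\label{normal}
For every small enough $r$ there exist a finite dimensional space $\Lambda\subset\cO(M_{s_0})$ and a germ of analytic map $\lambda:(\cP_r,0)\to(\cP[\Lambda],0)$ such that
\[
\ph^u\in\ph^{\lambda(u)}\,\cC(F_J)\cdots\cC(F_1).
\]
The restriction of $\lambda'(0)$ to $\cP[\Lambda]$ is the identity.
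\end{thm}

\begin{proof}
Let $K:\cH_{\theta r}\to\cH_{r/\theta}$ be the operator which gives $R'(0)$. By Montel's theorem it induces a compact operator on $\cH_r$. So $I-K$ has a finite dimensional kernel, with a closed complement $W$, and a closed range $E$ of finite codimension.

We claim that $E+\cO(M_{s_0})=\cH_r$. Otherwise a non-zero continuous linear form $T$ vanishes on both summands. Then $T=T\circ K$, so $|T(h)|\le C|h|_{\theta r}$. The closure of $M_{\theta r}$ is a sublevel set of a strictly plurisubharmonic exhaustion function of $M_{s_0}$. By the Oka--Weil theorem \cite[\S5.2]{Hor}, every $h\in\cH_r$ is therefore a limit of elements of $\cO(M_{s_0})$ for the norm $|\cdot|_{\theta r}$. Hence $T=0$, a contradiction. We can thus choose a complement $\Lambda\subset\cO(M_{s_0})$ of $E$.

Define the normal form operator, near the origin, by
\[
\Theta:\cP_r\times\cP[W]\times\cP[\Lambda]\to\cP_r,\qquad
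\Theta(u,h,\lambda)=h-\bar\lambda\sh R(u\sh h).
\]
The product $u\sh h$ lowers the width from $r$ to $\theta r$, the map $R$ raises it to $r/\theta$, and the last product lowers it back to $r$. So $\Theta$ is an analytic map between fixed Banach spaces. Its derivative at the origin is
\[
(u,h,\lambda)\mapsto(I-K)h+\lambda-Ku .
\]
The operator $(h,\lambda)\mapsto(I-K)h+\lambda$ is an isomorphism $W\times\Lambda\to\cH_r$, and hence also between the spaces of paths. The implicit function theorem solves $\Theta=0$ by analytic germs $h(u)$ and $\lambda(u)$. Since $Ku=u$ modulo $E$, the derivative $\lambda'(0)$ is, at each time, the projection onto $\Lambda$ along $E$.

Finally, $\Theta=0$ gives $\ph^{R(u\sh h)}=\ph^\lambda\ph^h$. By Proposition \ref{gain},
\[
\ph^u\ph^h\in\ph^\lambda\,\ph^h\,\cC(F_J)\cdots\cC(F_1).
\]
The sets $\cC(F_j)$ are invariant under conjugation, so $\ph^h$ cancels.
\end{proof}

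\section{A generalization of Banyaga's theorem}\label{banyaga}

A homomorphism $\Phi$ carries no a priori information on $\Phi(\ph^\lambda)$. In contrast, the size of $\Phi$ on $\cC(F)$ is controlled by the single element $\Phi(F)$. We therefore begin by trading the counter term for a few more commutators.

\subsection*{Elimination of $\lambda$}

\begin{thm}\label{elim}
Let $F_1,\dots,F_J$ be as in Theorem \ref{A} and let $s>0$. There is $\tau_0>0$ such that, if $E_i=\ph_{z_i}^{\tau_i}$ with $0<\tau_i\le\tau_0$, then
\[
\ph^u\in\cC(F_J)\cdots\cC(F_1)\,\cC(E_\ell)\cdots\cC(E_1)
\]
for all $u$ in a neighborhood of $0$ in $\cP_s$. The neighborhood depends on the $\delta_j$ and the $\tau_i$.
\end{thm}

\begin{proof}
Apply Theorem \ref{normal} with $2r<\min(s,s_0/4)$. By Lemma \ref{brackets} there are linear maps $S_i:\Lambda\to\cO(M_{s_0})$ such that $\xi=\mean\xi+\sum_i\{z_i,S_i\xi\}$ on $\Lambda$. For small $\xi\in\cP[\Lambda]$ put
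\[
h_i=\tau_i^{-1}S_i\xi,\qquad c_i=(h_i\circ E_i)\sh\bar h_i,\qquad c(\xi)=\mean\xi+c_1\sh\cdots\sh c_\ell\in\cP_{2r}.
\]
Then $\ph^{c_i}=E_i^{-1}\ph^{h_i}E_i(\ph^{h_i})^{-1}$ belongs to $\cC(E_i)$. The term $\mean\xi$ depends only on time and does not affect the flow. We have
\[
c'(0)\cdot\xi=\mean\xi+\sum_i\frac{(S_i\xi)\circ E_i-S_i\xi}{\tau_i}.
\]
As $\Lambda$ is finite dimensional, $c'(0)$ tends in norm to the inclusion $\cP[\Lambda]\to\cP_{2r}$ when $\tau_0\to0$. So $\lambda'(0)\circ c'(0)$ is invertible if $\tau_0$ is small. By the implicit function theorem, for every small $u$ there is $\xi$ such that
\[
\lambda\big(u\sh c(\xi)\big)=0 .
\]
Then $\ph^u\ph^{c(\xi)}\in\cC(F_J)\cdots\cC(F_1)$, as required.
\end{proof}

An \emph{invariant pseudo-norm} on $G$ is a function $\nu:G\to[0,\infty)$ which vanishes at the identity, is subadditive, and is invariant under inversion and conjugation. It is \emph{separable} if the pseudo-distance $\nu(g^{-1}g')$ is separable.

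\begin{cor}[Automatic continuity]\label{cont}
Let $\nu$ be a separable invariant pseudo-norm on $G$. If $u^k\to u$ in $\cP_s$, then $\nu\big((\ph^u)^{-1}\ph^{u^k}\big)\to0$.
\end{cor}

\begin{proof}
Since $X_u$ is tangent to $M$, the flow of $u$ maps some tube $M_{s'}$ into $M_{s/2}$. By \eqref{difference}, $\bar u\sh u^k\to0$ in $\cP_{s'}$. We may therefore assume $u=0$.

Let $\eps,\delta>0$ and let $Z$ be an analytic function. Countably many open balls of radius $\eps/2$ cover $G$. One of them contains $\ph_Z^t$ for two distinct values of $t\in(0,\delta)$. Taking their difference, we find $t\in(0,\delta)$ with $\nu(\ph^t_Z)<\eps$.

We can thus choose the $\delta_j\le\delta_0$ such that $\nu(F_j)<\eps$, and then the $\tau_i\le\tau_0$ such that $\nu(E_i)<\eps$. On $\cC(F)$ we have $\nu\le2\nu(F)$. By Theorem \ref{elim}, $\nu(\ph^{u^k})\le2(J+\ell)\eps$ for large $k$. The numbers $J$ and $\ell$ do not depend on $\eps$.
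\end{proof}

\subsection*{The derivative of a homomorphism}
Let $\Phi:G\to\Symp^\infty(N)$ be a homomorphism, and let $\A=C^\omega(M)$. We use three classical facts \cite{Ban78}, \cite[Chapter 10]{MS}. The group $\Symp^\infty(N)$ is separable and locally path connected, so it has countably many components. The quotient of its identity component by $\Ham^\infty(N)$ is abelian. Every smooth path in $\Ham^\infty(N)$ is generated by a Hamiltonian.

\begin{prop}\label{derivative}
The image of $\Phi$ lies in $\Ham^\infty(N)$. There is a homomorphism of Lie algebras $\psi:\A\to C^\infty(N)$, vanishing on constants, such that
\begin{equation}\label{equiv}
\Phi(\ph^u)=\ph^{\psi u},\qquad \psi(H\circ g)=(\psi H)\circ\Phi(g)
\end{equation}
for all analytic Hamiltonians $u$, all $H\in\A$ and all $g\in G$.
\end{prop}

\begin{proof}
\emph{The image.} Cutting the time interval, we write any $\ph^u$ as a product of time-one maps of arbitrarily small elements of one space $\cP_s$. Let $\nu(g)=0$ if $\Phi(g)$ is in the identity component, and $\nu(g)=1$ otherwise. This invariant pseudo-norm is separable, so it vanishes by Corollary \ref{cont}. By Theorem \ref{elim} the small factors are products of commutators. Hence $\Phi(G)\subset\Ham^\infty(N)$.

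Hofer's metric is separable by \eqref{difference}. So Corollary \ref{cont} applies to $\nu(g)=\|\Phi(g)\|$, and gives:
\begin{equation}\label{hofer}
u\mapsto\Phi(\ph^u)\ \text{ is continuous from $\cP_s$ to Hofer's metric.}
\end{equation}

\emph{One-parameter groups.} The space $C^\infty([0,1]\times N)$ is a Polish group for $\sh$, and $\Ham^\infty(N)$ is its quotient by a closed normal subgroup. This gives a Polish group topology on $\Ham^\infty(N)$, finer than both the $C^\infty$ topology and Hofer's. A continuous injection between Polish spaces sends Borel sets to Borel sets \cite[15.1]{Kec}. We apply this to the inclusion of $\Ham^\infty(N)$ in its Hofer completion.

It follows from \eqref{hofer} that, for $H\in\A$, the homomorphism $t\mapsto\Phi(\ph_H^t)$ is Borel for the Polish topology. A Borel homomorphism between Polish groups is continuous \cite[9.10]{Kec}. A continuous action of $\R$ by smooth diffeomorphisms is a smooth flow \cite[Chapter V]{MZ}. Hence
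\[
\Phi(\ph^t_H)=\ph^t_{\psi H}
\]
for a unique smooth function $\psi H$ of zero mean. By uniqueness, $\psi$ is homogeneous, vanishes on constants and satisfies the second identity in \eqref{equiv}.

\emph{Additivity.} Let $H,K\in\A$. The Hamiltonian
\[
u^k_t=H+K\circ\ph_H^{-(t-\lfloor kt\rfloor/k)}
\]
has time-one map $(\ph_H^{1/k}\ph_K^{1/k})^k$, and it tends to $H+K$ in some $\cP_s$. By \eqref{hofer}, $(\ph_{\psi H}^{1/k}\ph_{\psi K}^{1/k})^k$ tends to $\ph^1_{\psi(H+K)}$ in Hofer's metric. By the same formula on $N$ and \eqref{difference}, it also tends to $\ph^1_{\psi H+\psi K}$. So these two maps are equal. Replacing $H,K$ by $tH,tK$ shows that $\psi$ is linear.

\emph{Continuity and brackets.} Suppose that $H_k\to H$ in $\cH_s$ and $\psi H_k\to L$ in $C^\infty(N)$. By \eqref{hofer} and \eqref{difference}, $\ph^t_L=\ph^t_{\psi H}$ for all $t$, so $L=\psi H$. By the closed graph theorem, $\psi:\cH_s\to C^\infty(N)$ is continuous. We may then differentiate $\psi(K\circ\ph^t_H)=(\psi K)\circ\ph^t_{\psi H}$ at $t=0$, which gives $\psi\{H,K\}=\{\psi H,\psi K\}$. The first identity in \eqref{equiv} holds for step paths $u$, and passes to the limit by \eqref{hofer} and \eqref{difference}.
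\end{proof}

\subsection*{The moment map}
For $y\in N$, let $\mu_y$ be the linear form $H\mapsto(\psi H)(y)$ on $\A$. Let $k_0=\lfloor\dim N/\dim M\rfloor$.

\begin{prop}\label{atoms}
Each $\mu_y$ is of the form
\[
\mu_y(H)=\sum_{i=1}^ka_i\big(H(x_i)-\mean H\big),
\]
with distinct points $x_i\in M$, $0\le k\le k_0$, and non-zero weights $a_i$ bounded independently of $y$.
\end{prop}

\begin{proof}
\emph{An ideal of finite codimension.} The bilinear form
\begin{equation}\label{form}
(H,K)\mapsto\mu_y\{H,K\}=\{\psi H,\psi K\}(y)
\end{equation}
has rank at most $\dim N$. So its kernel $B$ has finite codimension in $\A$. The identity
\[
\{HH',K\}=\{H,H'K\}+\{H',HK\}
\]
shows that $B$ is closed under multiplication. It therefore acts by multiplication on the finite dimensional space $\A/B$. The kernel $I=\{H\in B:H\A\subset B\}$ of this action is an ideal of finite codimension of the ring $\A$.

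Every proper ideal of $\A$ has a common zero, since otherwise it would contain an invertible sum of squares. So the maximal ideals are the ideals $\mathfrak m_x$ of points $x\in M$. As $\A/I$ is finite dimensional, $I\supset\bigcap_{x\in S}\mathfrak m_x^b$ for a finite set $S$ and an integer $b$. By Cartan's Theorem B on a thin tube, a function vanishing to order $b$ at $x$ is a combination, with coefficients in $\A$, of the monomials of degree $b$ in $z-x$. Thus $I$ contains all the functions vanishing to order $b$ on $S$.

\emph{The form $\mu_y$ is a distribution.} Let $H\in\A$ have zero mean and vanish to order $b$ on $S$. By Lemma \ref{brackets} and \eqref{bracket}, $H\Omega^n=d\beta$ with $\beta$ analytic. Near each $x\in S$, Poincar\'e's lemma gives a primitive of $H\Omega^n$ vanishing to order $b$ at $x$. It differs from $\beta$ by an exact form $d\gamma_x$. Let $\gamma$ be a polynomial form with the same $b$-jet as $\gamma_x$ at each $x\in S$. Then $\beta-d\gamma=\alpha\wedge\Omega^{n-1}$, where the analytic $1$-form $\alpha$ vanishes to order $b$ on $S$.

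For the induced metric we have $\alpha=\sum_i\alpha(\nabla z_i)\,dz_i$, and the coefficients $\alpha(\nabla z_i)$ belong to $I\subset B$. By \eqref{bracket}, $\mu_y(H)=0$. Consequently $\mu_y$ is a linear combination of the mean and of finitely many derivatives of Dirac masses at points of $S$.

In particular $\mu_y$ extends continuously to $C^\infty(M)$. By \eqref{equiv} and the density of $G$,
\begin{equation}\label{bounded}
|\mu_y(H\circ g)|\le\max|\psi H|\qquad\text{for all }H\in\A,\ g\in\Ham^\infty(M).
\end{equation}

\emph{No derivative occurs.} Suppose that the part $\mu^x$ of $\mu_y$ supported at $x\in S$ has order $m\ge1$. Powers of linear forms span the homogeneous polynomials. So there are Darboux coordinates $(q,p)$ centered at $x$ such that $\mu^x(q_1^m)\ne0$. Choose $H\in\A$ whose $m$-jet at $x$ is $q_1^m$. Let $g_t$ be the flow of $\pm q_1p_1$, cut off away from the other points of $S$, with the sign such that $q_1\circ g_t=e^tq_1$ near $x$. Then
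\[
\mu_y(H\circ g_t)-\mu_y(H)=(e^{mt}-1)\,\mu^x(q_1^m),
\]
which contradicts \eqref{bounded}. As $\mu_y(1)=0$, the form $\mu_y$ has the announced expression.

\emph{Number and size of the atoms.} The form \eqref{form} now equals $\sum_ia_i\{H,K\}(x_i)$, which has rank $k\dim M$. Hence $k\le k_0$. If $k_0\ge1$, fix distinct points $o_1,\dots,o_{k_0}$, and $H_0\in\A$ of zero mean, equal to $1$ at $o_1$ and to $0$ at the others. Given $i$, some $g\in\Ham^\infty(M)$ sends $x_i$ to $o_1$ and the other atoms to other points $o_j$. Then $a_i=\mu_y(H_0\circ g)$, and $|a_i|\le\max|\psi H_0|$ by \eqref{bounded}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B} for $*=\omega$]
Put $\sigma_y=\sum a_i\delta_{x_i}$. Proposition \ref{atoms} gives $\osc\psi H\le C\osc H$. Together with \eqref{equiv} and Lemma \ref{gen}, this yields $\|\Phi(g)\|\le C\|g\|$.

It remains to extend $\psi$ continuously to $C^\infty(M)$. We may assume $k_0\ge1$. Let $H\in\A$ and $m\ge1$. In a chart of $N$, consider a finite difference of order $m$ and step $h$ in a unit direction $e$:
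\[
\Delta(H)=h^{-m}\sum_{j=0}^m(-1)^{m-j}\binom mj(\psi H)(y+jhe).
\]
It depends only on $\mean H$ and on the values of $H$ at $b=(m+1)k_0$ points $x_1,\dots,x_b$, not necessarily distinct.

Extend $H$ to $\R^\ell$ using $\pi$ and a cutoff. Kergin interpolation \cite{Mic} provides a polynomial of degree less than $b$ which agrees with $H$ at the $x_j$,\[
Q_0(z)=\sum_{j=1}^{b}\int_{\Sigma_{j}}D^{j-1}H(t_1x_1+\dots+t_jx_j)\cdot(z-x_1,\dots,z-x_{j-1})\,dt ,
\]
where $\Sigma_j$ is the standard simplex with $j$ vertices, of volume $1/(j-1)!$. Its coefficients are bounded by $C\|H\|_{C^b}$, uniformly in the points. Add to $Q_0$ a multiple of $\prod_j|z-x_j|^2$, to obtain a polynomial $Q$ with $\mean Q=\mean H$. The mean of this product is bounded below by compactness, so the coefficients of $Q$ obey the same bound.

Now $\Delta(H)=\Delta(Q)$. The finitely many monomials of degree at most $2b$ have smooth images under $\psi$, so $|\Delta(Q)|\le C\|H\|_{C^b}$. Letting $h\to0$, we bound the derivatives of order $m$ of $\psi H$ by $C\|H\|_{C^b}$. As $\A$ is dense in $C^\infty(M)$, the map $\psi$ extends as claimed.
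\end{proof}

\subsection*{The smooth group}
We pass to $\Ham^\infty(M)$ with standard tools: fragmentation, and the displacement inequality of Eliashberg and Polterovich \cite{EP}. We also need two theorems of Banyaga \cite{Ban78}. First, $\Ham^\infty(M)$ is simple. Second, a Hamiltonian of zero mean with compact support in an open ball of $\R^{2n}$ generates a product of commutators of compactly supported Hamiltonian diffeomorphisms of that ball. See \cite{Edt} for refinements of perfectness near the identity.

\begin{proof}[Proof of Theorem \ref{B} for $*=\infty$]
Choose an analytic structure on $(M,\Omega_M)$, and let $\psi$ be the map associated with the restriction of $\Phi$ to $G$. The normal subgroup $\Phi^{-1}(\Ham^\infty(N))$ contains $G$, so it is the whole group. Let $\nu(g)=\|\Phi(g)\|$. It suffices to show that
\begin{equation}\label{smooth}
\nu(\ph^u)\to0\qquad\text{when }u\to0\text{ in }C^\infty([0,1]\times M).
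\end{equation}
Indeed, approximating a smooth $u$ by analytic Hamiltonians and using \eqref{difference}, we then get $\Phi(\ph^u)=\ph^{\psi u}$. The Lipschitz bound follows, and it extends this formula to regulated $u$.

Let $B(\rho)$ be the open ball of radius $\rho$ in $\R^{2n}$. The smooth Hamiltonians of zero mean supported in the closure of $B(2)$ form a Polish group for $\sh$. Let $X_k$ be the set of those whose time-one map is a product of $k$ commutators of compactly supported Hamiltonian diffeomorphisms of $B(3)$. These sets cover the group. They are countable unions of projections of closed sets, so they have the Baire property. One of them is not meager, and by Pettis' theorem \cite[9.9]{Kec} some $X_{k_1}$ is then a neighborhood of $0$. By scaling, the same $k_1$ works for $B(2\rho)\subset B(3\rho)$.

Using cubic lattices in finitely many Darboux charts, cover $M$, for small $\rho$, by Darboux balls $B_i(\rho)$. We can divide them into $k_2$ families, with $k_2$ independent of $\rho$, so that in each family the balls $B_i(20\rho)$ are disjoint. Let $U$ be the union of the closures of the $B_i(3\rho)$ in one family. A sum of rescaled cut-off translations displaces $U$ from itself, and has a Hamiltonian of size $O(\rho^2)$. An analytic approximation $F\in G$ still displaces $U$, and $\nu(F)\le C\rho^2$ by the analytic case. If $a$ and $b$ are supported in $U$, then $[a,b]=[[a,F],b]$, hence
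\[
\nu([a,b])\le4\nu(F)\le4C\rho^2 .
\]

Fix $\rho$, and let $u$ be small and, without loss, of zero mean. Write $u=\sum u^i$, where $u^i$ has zero mean, is supported in $B_i(\rho)$ and depends linearly and continuously on $u$. To do so, use a partition of unity and move the resulting masses along a spanning tree of the cover. Number the balls family by family, and put $v^i=u^1+\dots+u^i$. Then $\ph^u$ is the product of the maps $(\ph^{v^{i-1}})^{-1}\ph^{v^i}$.

By \eqref{difference}, these maps are generated by $u^i_t\circ\ph_t^{v^{i-1}}$. These Hamiltonians are small, have zero mean and are supported in $B_i(2\rho)$. So each factor is a product of $k_1$ commutators supported in $B_i(3\rho)$. The product over one family is then a product of $k_1$ commutators supported in $U$. Therefore $\nu(\ph^u)\le4Ck_1k_2\rho^2$ for small $u$. Since $\rho$ is arbitrary, \eqref{smooth} follows.
\end{proof}

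\subsection*{Equal dimensions}

\begin{proof}[Proof of Theorem \ref{Cthm}]
If $\dim N<\dim M$, all the $\sigma_y$ vanish and $\Phi$ is trivial. Suppose that the dimensions are equal and that $\Phi$ is not trivial. Then $\sigma_{y_0}=a\delta_{x_0}$ for some $y_0$, with $a\ne0$. By \eqref{equiv}, $\sigma_{\Phi(g)y}=g_*\sigma_y$ for $g\in G$. So $\sigma_y$ is an atom of weight $a$ for all $y$ in the orbit $O=\Phi(G)y_0$. By compactness of $M$, the same holds on the closure of $O$.

Wherever $\sigma_y\ne0$, the form \eqref{form} has rank $\dim N$. There the fields $X_{\psi H}$ span $T_yN$, and the orbit of $y$ is open. It follows that $O$ is open and closed, hence $O=N$. Writing $\sigma_y=a\delta_{p(y)}$, we get
\begin{equation}\label{cover}
\psi H=a\,(H\circ p-\mean H).
\end{equation}
Taking $H=z_i$ shows that $p$ is smooth. As $\psi$ preserves brackets, $a\{H\circ p,K\circ p\}=\{H,K\}\circ p$. So $p$ is a local diffeomorphism, hence a finite covering, and $\Omega_N=a\,p^*\Omega_M$. By \eqref{cover}, the flow of $\psi u$ is the lift of the flow of $u$.
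\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Let $\Phi:\Gamma\to\Gamma'$ be an isomorphism. Apply Theorem \ref{Cthm} to the restrictions of $\Phi$ and $\Phi^{-1}$ to the two Hamiltonian groups. The dimensions are equal, and we obtain coverings $p:N\to M$ and $q:M\to N$.

For any $g\in\Gamma$ we have $\ph^t_{H\circ g}=g^{-1}\ph^t_Hg$, so $\psi(H\circ g)=(\psi H)\circ\Phi(g)$. By \eqref{cover}, $p\circ\Phi(g)=g\circ p$. In the same way $q\circ g=\Phi(g)\circ q$. Hence $p\circ q$ commutes with $G$, and by density with $\Ham^\infty(M)$. The stabilizer of a point in this group fixes no other point, so $p\circ q=\id$. Since $q$ is onto, $p$ is a diffeomorphism.

It remains to prove that $p$ is analytic. Embed $N$ analytically in a Euclidean space. For $H\in\A$, every map $f_t=\ph^t_{\psi H}$ is analytic, since it belongs to $\Gamma'$. Let $T_m$ be the set of $t$ such that $f_t$ has a holomorphic extension to the tube $N_{1/m}$, bounded by $m$. These sets cover $\R$, and they are closed by Montel's theorem. One of them therefore contains an interval $[t_0,t_1]$, which we may take as short as we like.

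The map $f=\int_{t_0}^{t_1}f_t\,dt$ is then an analytic immersion. Since $\partial_tf_t=df_t\cdot X_{\psi H}$, we have
\[
df\cdot X_{\psi H}=f_{t_1}-f_{t_0}.
\]
So $X_{\psi H}$ is analytic, and so is $\psi H$. Taking $H=z_i$ in \eqref{cover} completes the proof.
\end{proof}

\begin{rmk}
The proof of continuity uses Hofer's metric on the target in an essential way. It does not apply to actions on $N$ which preserve no symplectic form. In particular it does not give the analytic version of Filipkiewicz's theorem for full diffeomorphism groups.
\end{rmk}

\appendix

\section{Splitting of a Hamiltonian flow}

The iteration below is that of \cite[Theorem 4.1]{For}. We run it on Hamiltonians rather than on maps, so that the factors are Hamiltonian, real and holomorphic in the data. The notation is that of section \ref{linear}.

\begin{prop}\label{split}
Fix a pair of bumps, $r\le s_0/4$ and $\theta\in(1/2,1)$. There are regular maps $a:\cP(D_r)\to\cP(A_{\theta r})$ and $b:\cP(D_r)\to\cP(B_{\theta r})$ such that $\ph^u=\ph^{a(u)}\ph^{b(u)}$ for all small real $u$.
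\end{prop}

\begin{proof}
Let
\[
\theta'=\frac{1+\theta}2,\qquad r_m=\theta'r+2^{-m}(1-\theta')r,\qquad d_m=\frac{r_m-r_{m+1}}4 .
\]
We construct $u^m\in\cP(D_{r_m})$, $p^m\in\cP(A_{r_m})$ and $q^m\in\cP(B_{r_m})$, starting from $u^0=u$ and $p^0=q^0=0$. Put $\eps_m=|u^m|$. Lemma \ref{cousin}, applied at each time, gives $u^m=a^m+b^m$ at the width $r_m-d_m$, with $|a^m|,|b^m|\le Cd_m^{-2n}\eps_m$. Define
\[
u^{m+1}=(-a^m)\sh\big(u^m\sh\overline{b^m}\,\big),\qquad p^{m+1}=(-a^m)\sh p^m,\qquad q^{m+1}=b^m\sh q^m ,
\]
where the bar is the inverse \eqref{law}. Each formula uses at most three operations, and each operation costs a width $d_m$. For real $u$, induction gives
\begin{equation}\label{invariant}
\ph^{p^m}\ph^u=\ph^{u^m}\ph^{q^m}\qquad\text{on }M .
\end{equation}

Let $\tau=4n+2$ and $x_m=C_1d_m^{-\tau}\eps_m$. If $C_1$ is large and $x_m\le1$, Lemma \ref{comp} applies to all the operations of step $m$. The linear terms of $u^{m+1}$ cancel, so $\eps_{m+1}\le C_2d_m^{-\tau}\eps_m^2$, with $C_2$ independent of $C_1$. For $C_1\ge2^\tau C_2$ large enough, we get
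\[
x_{m+1}\le x_m^2,\qquad |p^{m+1}-p^m|\le x_m(1+|p^m|),\qquad |q^{m+1}-q^m|\le x_m(1+|q^m|).
\]
If $x_0\le1/4$, the construction goes on forever and $\sum x_m\le2x_0$. The sequences $p^m$ and $q^m$ are then bounded. They converge on $A_{\theta'r}$ and $B_{\theta'r}$, uniformly in $u$.

The limits $p$ and $q$ are thus holomorphic in $u$. They satisfy $p=-a^0+O(|u|^2)$ and $q=b^0+O(|u|^2)$, so they are regular. Letting $m\to\infty$ in \eqref{invariant} gives $\ph^p\ph^u=\ph^q$. Take $a=\bar p$ and $b=q$.
\end{proof}

\section{Analytic generating Hamiltonians}\label{generating}

This is the usual generating function argument \cite[Chapter 9]{MS}, carried out in the analytic class.

\begin{lemma}\label{gen}
Let $u$ be a regulated path in $C^\infty(M)$ such that $\ph^u$ is analytic, and let $\eps>0$. There is an analytic Hamiltonian $u'$ with $\ph^{u'}=\ph^u$ and $\int_0^1\osc u'_t\,dt\le\int_0^1\osc u_t\,dt+\eps$.
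\end{lemma}

\begin{proof}
Approximate $u$ in $L^1([0,1],C^3(M))$ by a polynomial $v$ in $(t,z)$. The Hamiltonian isotopy $(\ph^v_t)^{-1}\ph^u_t$ is then $C^1$-close to the identity, and its end point $e$ is analytic.

Weinstein's theorem identifies a neighborhood of the diagonal in $(M\times M,-\Omega\oplus\Omega)$ with a neighborhood of the zero section of $T^*M$. The identification can be chosen analytic. Indeed its construction uses only a tubular neighborhood, integration along the fibers and the flow of Moser's vector field, all of which are analytic for an analytic metric.

In this chart, a $C^1$-small symplectic isotopy starting at the identity is Hamiltonian if and only if its graphs are exact $1$-forms. So the graph of $e$ is that of $dS$, with $S$ analytic and $dS$ small in $C^1$. The forms $t\,dS$ define a Hamiltonian isotopy from the identity to $e$, analytic in $(t,x)$. Its vector field is small. Its Hamiltonian $v'$, normalized to vanish at a base point, is therefore analytic and small. Take $u'=v\sh v'$.
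\end{proof}

If $\ph^u$ is only smooth, the same proof gives a Hamiltonian $u'$ which is smooth in $(t,x)$. This justifies the use of regulated Hamiltonians in the definitions of $\Ham^\infty$ and of Hofer's norm.

\end{document}
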